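\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}

\title{On the nonexistence of shortest paths for the incompressible 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The motions of an ideal fluid are geodesics in the group of volume preserving diffeomorphisms. Shnirelman proved in 1985 that in three dimensions two configurations need not be joined by a shortest path. We show that this can happen also in two dimensions. For every $k$ we give an example of class $C^k$ in a plane domain with analytic boundary, and we give a $C^\infty$ example on a Riemannian disc. Minimizing sequences converge to a steady flow with unbounded vorticity. To leading order this flow is given by a map of separation of variables type whose Jacobian vanishes at one label.
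\end{abstract}

\section{Introduction}

Arnold \cite{arnold} observed that the incompressible Euler equations describe the geodesics of the $L^2$ metric on the group of volume preserving diffeomorphisms. This leads to the shortest path problem: given a diffeomorphism $h$ that can be reached from the identity, is there a way of reaching it with least length?

Ebin and Marsden \cite{EM} solved the problem when $h$ is close to the identity in a high Sobolev norm. Shnirelman \cite{S85} found a diffeomorphism of the three dimensional cube for which there is no shortest path. This example was the starting point of Brenier's theory of generalized flows \cite{B89,B13,S94}.

Shnirelman's argument uses the third direction to let particles pass each other, and it has no counterpart in the plane. There the endpoint controls how the trajectories are braided, and the group has infinite diameter \cite{ER}. Moreover, on closed surfaces the exponential map is Fredholm of index zero, which is false in three dimensions \cite{EMP,S05}. So there were reasons to hope that in two dimensions a shortest path always exists. To our knowledge the question has stayed open; see \cite[Chapter IV]{AK} and the problem list \cite{KMS}. Other aspects of the two dimensional problem are studied in \cite{BFS,gwozdz}, which concern generalized flows in the disc, and in \cite{SZ}, which concerns estimates for the distance.

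We show in Theorem \ref{main} that the answer is negative. For each finite $k$ we obtain a Euclidean domain and a map $h\in C^k$, which gives a counterexample in each of the Sobolev groups of Ebin and Marsden. On a disc with a suitable smooth metric we can take $h$ to be a smooth isometry. Our plane domains are not convex and they depend on $k$. We do not settle the case of the square, nor the case of a $C^\infty$ endpoint with the Euclidean metric.

We describe the flow in labels, as in the work of Saleva and Tuomela \cite{ST} on explicit solutions. They use the quasi Lagrangian description, where the Jacobian with respect to the labels is only required to be independent of time, and they look for maps in which time and labels are separated. The resulting conditions are polynomial in the derivatives of the map, so they still make sense if the Jacobian vanishes. We let it vanish at exactly one label. The flow is then smooth in the labels, while its vorticity is infinite at one point. If the particles near this point complete half a turn almost simultaneously, the singularity is hidden from the final configuration.

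It remains to show that the singular flow is shorter than every regular path. Brenier's criterion \cite{B89}, which is a bound on the Hessian of the pressure, does not apply to it. Instead we combine two classical tools. One is the Calabi invariant, which was used to bound lengths in \cite{ER}. The other is the construction of a Lagrangian from a measure on its extremals by Crofton's formula, as in Busemann's work \cite{busemann}.

Section 2 contains the background. The main result is stated in Section 3, together with the class of flows that we use. These flows are constructed in Section 4, and in Section 5 we compare them with regular paths. Section 6 describes the singularity.

\section{Preliminaries}

\subsection{Notation}

Points of the fluid domain are written $z=(x,y)$, and the corresponding derivatives $\partial_1,\partial_2$. Labels are written $w=(x,s)$, and the subscripts $x$ and $s$ denote derivatives with respect to the labels. The rotation by the angle $\theta$ is $M(\theta)$.

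A smooth function is \emph{flat} if its Taylor series at the origin is zero. The quotient of a flat function by a smooth function that is bounded below by $c|w|^n$ is flat. We also use the following consequence of the Morse lemma. If $B$ has a nondegenerate minimum $B(0)=0$ and $q$ is smooth, then $\int_{B<e}q\,dw$ is a smooth function of small $e\ge0$.

\subsection{Paths}

Let $D\subset\R^2$ be a bounded simply connected domain with smooth boundary. Let $g$ be a smooth metric on $\overline D$ with $\det g=1$, so that its area element is $dx\,dy$. We write $\|V\|^2=\int_Dg(V,V)$.

A \emph{regular path} is the flow $Y^t$, $0\le t\le\pi$, $Y^0=\id$, of a vector field
\[
 V=(a,b)\in L^1\big(0,\pi;W^{1,\infty}(D)\big)
\]
that is divergence free and tangent to the boundary. Its endpoint is $Y^\pi$. This class contains all piecewise $C^1$ curves starting at the identity in the area preserving groups of Sobolev class $H^\sigma$, $\sigma>2$. The length and the action are
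\[
 L(Y)=\int_0^\pi\|V\|\,dt\quad\text{and}\quad \A(Y)=\frac12\int_0^\pi\|V\|^2\,dt\,.
\]
We have $L^2\le2\pi\A$, with equality at constant speed, and a regular path stays regular when it is reparametrized to have constant speed. So a shortest path exists if and only if a path of least action exists.

We need the Calabi invariant in the form
\[
 C(Y)=\int_0^\pi\!\!\int_D y\,a\,dz\,dt\,.
\]
The following fact is classical, but we include the proof.

\begin{lemma}\label{calabi}
If two regular paths $Y$ and $\tilde Y$ have the same endpoint, then $C(Y)-C(\tilde Y)$ is an integer multiple of $|D|^2/2$.
\end{lemma}
\begin{proof}
Write $V=(\partial_2\phi,-\partial_1\phi)$ with $\phi=0$ on $\partial D$, and set
\[
 \Lambda(z)=\int_0^\pi(yx'-\phi)\,dt\,,
\]
where the integrand is evaluated along $(x,y)=Y^t(z)$. Since $\int_Dya=-\int_D\phi$, we have $\int_D\Lambda=2C(Y)$.

Let $(x+\delta x,y+\delta y)$ be the trajectory of a nearby point $\hat z$. By Taylor's formula and the equations of motion, the two integrands differ by
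\[
 (y\,\delta x)'+O\big(\|V(t)\|_{W^{1,\infty}}|\hat z-z|^2\big)\,.
\]
The integral of the first term depends only on $z$, $\hat z$ and the endpoint. Hence $\Lambda-\tilde\Lambda$ has zero differential and is constant. At a boundary point it equals the integral of $y\,dx$ over a closed curve in $\partial D$, which is an integer multiple of $|D|$.
\end{proof}

\subsection{Euler equations}

Let $\varphi(t,w)$ be the position of the particle with label $w$. In the Euclidean case the criterion used in \cite{ST} can be written as follows. Where $\det(d\varphi)\neq0$, the map $\varphi$ gives a solution of the Euler equations if the two forms
\begin{equation}\label{forms}
 d\varphi^1\wedge d\varphi^2\quad\text{and}\quad
 d\varphi^1_t\wedge d\varphi^1+d\varphi^2_t\wedge d\varphi^2
\end{equation}
do not depend on time. The vorticity is the second form divided by the first.

For a steady field $U=(\partial_2\psi,-\partial_1\psi)$ and a general metric $g$, put $\beta=g(U,\cdot)$ and $d\beta=\zeta\,dx\wedge dy$. Then $U$ is a solution if the vorticity $\zeta$ is a function of $\psi$.

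\section{General formulation of the problem}

Our main result is the following.

\begin{theorem}\label{main}
In each of the following cases there are $D$, $g$ and an area preserving diffeomorphism $h$ of $\overline D$ such that $h$ is the endpoint of some regular paths, but not of a shortest one.
\begin{enumerate}
\item The number $1\le k<\infty$ is given, $g$ is Euclidean, $\partial D$ is analytic and $h\in C^k(\overline D)$.
\item $k=\infty$, the metric $g$ is smooth, and $h=-\id$ is an isometry of $g$.
\end{enumerate}
More precisely, there is a continuous vector field $U$, which is a smooth steady Euler flow outside one interior point and is not Lipschitz, such that for $\A_0=\frac\pi2\|U\|^2$ the following hold.
\begin{enumerate}
\item[(a)] There are paths with endpoint $h$ and velocity in $C([0,\pi];C^k(\overline D))$ whose actions tend to $\A_0$.
\item[(b)] Every regular path with endpoint $h$ satisfies
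\[
 \A(Y)\ge\A_0+\min_{\pm}\int_0^\pi\!\!\int_D\rho\,|V\mp U|^2\,dz\,dt\,,
\]
where $\rho$ is a fixed continuous function that is positive outside that point.
\end{enumerate}
\end{theorem}

The first statement follows from (a) and (b). Indeed, the infimum of the action is $\A_0$, and a path attaining it would have the velocity $\pm U$, which is not Lipschitz.

\subsection{A separated model}

The Kirchhoff type solutions of \cite{ST} are the maps $\varphi=A(t)w$. Let us consider the degenerate choice
\[
 A(t)=\begin{pmatrix}\cos t&\sin t\\0&0\end{pmatrix}.
\]
Both forms \eqref{forms} are constant, the first is zero and the second is not. Also $A(\pi)=-A(0)$. Adding cubic terms turns this map into a homeomorphism:
\begin{equation}\label{model}
 \varphi_0(t,w)=\Xi_0\big(M(-t)w\big)\,,\qquad
 \Xi_0(x,s)=\big(x,\ \tfrac12x^2s+\tfrac16s^3\big)\,.
\end{equation}
This is still a finite sum of functions of $t$ times functions of $w$. Its Jacobian is $|w|^2/2$ at all times, and $\varphi_0(\pi,\cdot)\circ\varphi_0(0,\cdot)^{-1}=-\id$. Its first component is the harmonic oscillation which Brenier \cite{B89} used to reflect an interval.

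The second form in \eqref{forms} is now constant only up to $O(|w|^4)$. So \eqref{model} has to be corrected, and we next describe the corrected maps.

\subsection{Profiles}

A \emph{profile} consists of smooth functions $y,v,B,Q,f$ of $w$, defined near the origin, and a smooth function $\Psi(e)$ of small $e\ge0$, with the following properties.

The functions $B$ and $Q$ are even in both variables, $y$ and $f$ are even in $x$ and odd in $s$, and $v$ is odd in $x$ and even in $s$. The functions $f$ and $\Psi(e)-e^2/2$ are flat, and
\begin{equation}\label{orders}
 B=\tfrac12|w|^2+O(|w|^4),\quad Q=1+O(|w|^4),\quad
 v=\tfrac12(xs^2-x^3)+O(|w|^5)\,.
\end{equation}
Finally, $\psi=\Psi(B)$ and $\beta=(s+f)\,dx+v\,dy$ satisfy
\begin{equation}\label{profile}
 y_s=BQ\,,\qquad d\psi=s\,dy-v\,dx\,,\qquad d\beta=Q\,ds\wedge dx\,.
\end{equation}

Given a profile, let $\Omega=\{B<E\}$, where $E>0$ is so small that $B$ is strictly convex, $Q>0$ and $|w|\le1$ on $\overline\Omega$, and $\Psi'>0$ on $(0,E]$. We will decrease $E$ finitely many times. The map $\Xi(x,s)=(x,y(x,s))$ is strictly increasing on vertical segments. Hence it is a homeomorphism of $\overline\Omega$ onto the closure of a smooth simply connected domain $D$, and a diffeomorphism outside the origin. The domain $D$ is symmetric in both axes. We use $\Xi$ to regard functions of $w$ as functions on $\overline D$, and we put
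\[
 U=(s,v)=(\partial_2\psi,-\partial_1\psi)\,.
\]
This field is continuous and tangent to $\partial D$. It is not Lipschitz, because $\partial_2s=1/(BQ)$.

\begin{lemma}\label{regularity}
If $q$ is smooth in $w$ and $q=O(|w|^n)$ with $n>3j$, then $q\in C^j(\overline D)$. In particular flat functions of $w$ are smooth on $\overline D$.
\end{lemma}
\begin{proof}
Outside the origin
\[
 \partial_1q=q_x-\frac{y_x}{BQ}\,q_s\quad\text{and}\quad\partial_2q=\frac{q_s}{BQ}\,.
\]
If the label derivatives of $q$ of each order $l$ are $O(|w|^{n-l})$, then the same holds for $\partial_1q$ and $\partial_2q$ with $n-3$ in place of $n$. So all derivatives of order at most $j$ in the variables $(x,y)$ tend to zero at the origin.
\end{proof}

\begin{lemma}\label{metric}
For small $E$ the formula $g=(\beta^2+d\psi^2)/\beta(U)$ defines a smooth metric on $\overline D$, invariant under the reflections in the axes, with $\det g=1$ and $g(U,\cdot)=\beta$. Its coefficients differ from the Euclidean ones by flat functions, and it is Euclidean if $f=0$.
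\end{lemma}
\begin{proof}
We have $\beta(U)=s^2+v^2+fs$, and \eqref{orders} gives $s^2+v^2\ge c|w|^6$. If $f=0$ the formula gives $dx^2+dy^2$. In general the difference is therefore flat, and it is smooth on $\overline D$ by Lemma \ref{regularity}. The remaining claims follow from $d\psi(U)=0$, from $\beta\wedge d\psi=\beta(U)\,dx\wedge dy$, and from the fact that the reflections preserve $\psi$ and change the sign of $\beta$.
\end{proof}

By \eqref{profile} the vorticity of $U$ in this metric is $\zeta=-1/B$. So $U$ is a steady Euler flow outside the origin. In the labels $U$ becomes the smooth field
\[
 Z=\frac{\Psi'(B)}{BQ}\,(B_s,-B_x)\,,
\]
whose first component is $s$. Its flow $\Phi^t$ preserves $B$ and the measure $BQ\,dw$, and hence also $Q\,dw$. The corrected version of \eqref{model} is $\varphi=\Xi\circ\Phi^t$, and the flow of $U$ is $X^t=\Xi\circ\Phi^t\circ\Xi^{-1}$.

Let us set
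\[
 S(e)=\int_{B<e}BQ\,dw\quad\text{and}\quad I(e)=\int_{B<e}Q\,dw\,,
\]
so that $S(e)$ is the area inside the streamline $B=e$. By the coarea formula the period of this streamline is
\begin{equation}\label{period}
 T(e)=\frac{S'(e)}{\Psi'(e)}=\frac{e\,I'(e)}{\Psi'(e)}\,.
\end{equation}
This is a smooth function with $T(0)=2\pi$. The map $-\id$ commutes with the flow and preserves each orbit, so it acts on each orbit as a shift in time. Since it is a nontrivial involution, the shift is half the period:
\begin{equation}\label{half}
 X^{T(B(z))/2}(z)=-z\,.
\end{equation}

\section{The spatial dependence}

We now find profiles whose period is almost constant.

\begin{theorem}\label{exist}
\begin{enumerate}
\item For each $N\ge1$ there is an analytic profile with $f=0$ and $T(e)=2\pi+e^N+O(e^{N+1})$.
\item There is a profile with $T(e)=2\pi$ for all small $e$.
\end{enumerate}
\end{theorem}

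The proof needs two Lemmas. Let $P(x)=\frac12x^2+\sum_{j\ge2}a_jx^{2j}$ be a polynomial, and consider the Cauchy problem
\begin{equation}\label{CK}
\begin{gathered}
 y_s=BQ\,,\quad v_s=y_x\,,\quad B_s=sQ\,,\qquad\text{where}\quad Q=\frac{1+y_x^2}{1+Bv_x}\,,\\
 y=0\,,\quad v=-PP'\,,\quad B=P\qquad\text{on } s=0\,.
\end{gathered}
\end{equation}

\begin{lemma}\label{cklemma}
Problem \eqref{CK} has a unique analytic solution near the origin. With $f=0$ and $\Psi(e)=e^2/2$ it is a profile.
\end{lemma}
\begin{proof}
Since $B(0)=0$, the Cauchy--Kovalevskaya theorem applies. The parities follow from uniqueness. We have $Q(0)=1$, and integrating the equations for $B$, $y$ and $v$ in turn gives
\[
 B=\tfrac12|w|^2+O(|w|^4)\,,\qquad y=\tfrac12x^2s+\tfrac16s^3+O(|w|^5)
\]
and the expansion of $v$ in \eqref{orders}. It follows that $Q=1+O(|w|^4)$.

Clearly $BB_s=sy_s$. The function $BB_x-sy_x+v$ vanishes on $s=0$, and its derivative in $s$ is
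\[
 (sBQ)_x-y_x-s(BQ)_x+v_s=0\,.
\]
Hence $d(B^2/2)=s\,dy-v\,dx$. Finally
\[
 d\beta=(1+v_sy_x-v_xy_s)\,ds\wedge dx=(1+y_x^2-Bv_xQ)\,ds\wedge dx=Q\,ds\wedge dx\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{triangular}
Let two polynomials $P$ differ by $cx^{2j}+O(x^{2j+2})$, where $j\ge2$, and denote the differences of the corresponding quantities by $\delta$. Then
\[
 \delta B=cx^{2j}+O(|w|^{2j+2}),\quad \delta y,\,\delta v=O(|w|^{2j+1}),\quad\delta Q=O(|w|^{2j+2})\,,
\]
and
\[
 \delta I(e)=-c\,(2e)^j\int_0^{2\pi}\cos^{2j}\theta\,d\theta+O(e^{j+1})\,.
\]
\end{lemma}
\begin{proof}
Suppose that $\delta Q=O(|w|^n)$, and let $l=\min(2j,n+2)$. Integrating \eqref{CK} in $s$ gives first $\delta B=\delta P+O(|w|^{n+2})=O(|w|^l)$, then $\delta y=O(|w|^{l+1})$, and then $\delta v=O(|w|^{l+1})$. Since $B$, $y_x$ and $v_x$ are $O(|w|^2)$, the formula for $Q$ gives $\delta Q=O(|w|^{l+2})$. Starting from $n=0$ we reach $n=2j+2$ after finitely many steps. This proves the first three claims.

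Now write the curve $B=e$ in polar coordinates as $r=r(e,\theta)$. Then
\[
 \delta(r^2/2)=-c\,(2e)^j\cos^{2j}\theta+O(e^{j+1})\,.
\]
Integrating in $\theta$ gives the last claim, because $Q=1+O(e^2)$ on this curve and $\delta Q$ contributes only $O(e^{j+2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
For the profiles of Lemma \ref{cklemma} we have $T=I'$. By Lemma \ref{triangular}, the coefficient of $e^{j-1}$ in $T$ depends only on $a_2,\dots,a_j$, and it is an affine function of $a_j$ with nonzero slope. Choosing $a_2,\dots,a_{N+1}$ one after another proves the first statement.

For the second statement we choose all the $a_j$ so that these coefficients vanish, and we solve \eqref{CK} for the partial sums of the resulting series. By Lemma \ref{triangular} each Taylor coefficient of $y,v,B,Q$ is eventually constant. The limits are formal power series which satisfy \eqref{orders} and \eqref{profile} with $f=0$ and $\Psi=e^2/2$.

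By Borel's lemma there are smooth functions $B$ and $Q$, even in both variables, with these Taylor series. Each Taylor coefficient of $I$ depends on finitely many coefficients of $B$ and $Q$, so $I(e)-2\pi e$ is flat. Let us define
\[
 y=\int_0^sBQ\,ds\,,\quad\Psi=\frac S{2\pi}\,,\quad\psi=\Psi(B)\,,\quad u=\frac{\psi_s}{y_s}\,,\quad v=uy_x-\psi_x\,.
\]
Then $d\psi=u\,dy-v\,dx$, and $\Psi(e)-e^2/2$ is flat because $S'=eI'$. The formal identities show that $u-s$ is flat and that $y$ and $v$ have the prescribed Taylor series.

We take $(x,u)$ as new labels and call them again $(x,s)$. This changes neither the parities nor any Taylor series. The identity $y_s=BQ$ stays true when $Q$ is replaced by $Q/u_s$, and the area $S$ is unchanged. It remains to put
\[
 f=\int_0^s\big(Q-1-v_sy_x+v_xy_s\big)\,ds\,.
\]
This function is flat, has the right parities, and gives $d\beta=Q\,ds\wedge dx$. So we have a profile, and $T=2\pi$ by \eqref{period}.
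\end{proof}

\section{The time dependence}

In case 1 of Theorem \ref{main} we use the first profile of Theorem \ref{exist} with $N=2k+2$. Then $g$ is Euclidean and $\partial D$ is analytic. In case 2 we use the second profile. In both cases we put $h=X^\pi$, so that $h=-\id$ in case 2 by \eqref{half}. For small $E$ we have
\begin{equation}\label{soft}
 T\ge2\pi\quad\text{and}\quad T'\ge0\qquad\text{on } [0,E]\,.
\end{equation}
The action of $X$ is $\A_0$, but $X$ is not a regular path.

\subsection{Regular paths to the endpoint}

\begin{lemma}\label{upper}
The map $h$ is an area preserving $C^k$ diffeomorphism, and statement (a) of Theorem \ref{main} holds. The paths can be chosen so that their velocities converge to $U$ in $L^2((0,\pi)\times D)$.
\end{lemma}
\begin{proof}
Let us split $U=U_1+U_2$, where $U_1=\frac{T(B)}{2\pi}U$. Both parts have stream functions that depend only on $B$. In case 2 we have $U_2=0$. In case 1 we have $U_2=O(|w|^{2N+1})$ and $2N+1>3(k+1)$, so $U_2\in C^{k+1}(\overline D)$ by Lemma \ref{regularity}. The flow $G^t$ of $U_2$ is therefore of class $C^{k+1}$. It preserves area and $B$, and hence $U_1$. By \eqref{half},
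\[
 h(z)=X^{\pi-T/2}(-z)=G^\pi(-z)\,,
\]
which proves the first claim.

Next we regularize $U_1$. Let $\chi$ be a smooth function of $B$ which equals one near $B=0$ and zero near $B=E$. For small $\varepsilon>0$ put
\[
 \Xi_\varepsilon=(x,\ y+\varepsilon s\chi)\,,\qquad J_\varepsilon=\det(d\Xi_\varepsilon)=BQ+\varepsilon(s\chi)_s\,.
\]
Then $J_\varepsilon>0$ on $\overline\Omega$, and $\Xi_\varepsilon=\Xi$ near $\partial\Omega$. So $\Xi_\varepsilon$ is an odd diffeomorphism of $\overline\Omega$ onto $\overline D$. Let
\[
 S_\varepsilon(e)=\int_{B<e}J_\varepsilon\,dw\quad\text{and}\quad
 Z_\varepsilon=\frac{S_\varepsilon'(B)}{2\pi J_\varepsilon}\,(B_s,-B_x)\,.
\]
The field $Z_\varepsilon$ is smooth and odd, it preserves $J_\varepsilon\,dw$, and all its orbits have period $2\pi$. Hence $V_\varepsilon=(\Xi_\varepsilon)_*Z_\varepsilon$ is smooth, divergence free and tangent to $\partial D$. As in \eqref{half}, its flow $H_\varepsilon^t$ satisfies $H^\pi_\varepsilon=-\id$.

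Near the origin $J_\varepsilon$ is comparable to $B+\varepsilon$, and elsewhere it is comparable to one. Moreover $S_\varepsilon'(e)\le C\max_{B=e}J_\varepsilon$. Thus $Z_\varepsilon$ and $V_\varepsilon$ are bounded uniformly in $\varepsilon$. By \eqref{period}, $V_\varepsilon\to U_1$ outside the origin as $\varepsilon\to0$.

The path $G^t\circ H^t_\varepsilon$ has the endpoint $h$. Its velocity $U_2+(G^t)_*V_\varepsilon$ is of class $C^k$, and it converges boundedly almost everywhere to $U_2+(G^t)_*U_1=U$.
\end{proof}

The next Lemma allows us to treat all homotopy classes of paths at once. We define $C(X)$ by the same formula as for regular paths.

\begin{lemma}\label{class}
Every regular path with endpoint $h$ satisfies $|C(Y)|\ge C(X)$.
\end{lemma}
\begin{proof}
By Lemmas \ref{calabi} and \ref{upper}, $C(Y)-C(X)$ is an integer multiple of $|D|^2/2$. So it is enough to show that $0\le C(X)\le|D|^2/4$. Integrating by parts,
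\[
 C(X)=\pi\int_Dy\,\partial_2\psi=\pi\int_D\big(\Psi(E)-\psi\big)=\pi\int_0^ES\,\Psi'\,de\,.
\]
By \eqref{period} and \eqref{soft} we have $0\le\Psi'\le S'/2\pi$. Since $S(E)=|D|$, the claim follows.
\end{proof}

\subsection{Crossings}

Let $\xi(t,w)$ be the first component of $\Phi^t(w)$. This is also the horizontal position of the particle with label $w$.

\begin{lemma}\label{once}
If $w_1\ne w_2$, then $\xi(\cdot,w_1)-\xi(\cdot,w_2)$ has at most one zero in $(0,\pi)$, and such a zero is simple.
\end{lemma}
\begin{proof}
Write $\Phi^t(w_i)=(x_i,s_i)$ and $e_i=B(w_i)$, where we may suppose that $e_1\le e_2$. Since $x_i'=s_i$ and the two points are distinct, all zeros of $x_2-x_1$ are simple.

The curve $B=e$ consists of two graphs $s=\pm\sigma(x,e)$, where $\sigma$ is even in $x$ and strictly increasing in $e$. Its right and left turning points are half a period apart. By symmetry, the time needed to go from $x=p$ to $x=q$ with exactly one turn is
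\[
 t_+(e)=\frac{T(e)}2-\int_{-p}^q\frac{dx}{\sigma(x,e)}\qquad\text{or}\qquad
 t_-(e)=\frac{T(e)}2+\int_{-p}^q\frac{dx}{\sigma(x,e)}\,,
\]
according to whether the turn is on the right or on the left.

Suppose that there are two consecutive zeros, separated by a time $\tau<\pi$, and let $p$ and $q$ be the common positions at these zeros. By \eqref{soft} each particle turns at most once during this time. At a zero we have $|s_1|\le|s_2|$ and $s_1\ne s_2$, so $s_2-s_1$ has the sign of $s_2$. The slopes at consecutive simple zeros have opposite signs. Hence the second particle turns, and by the symmetry $w\mapsto-w$ we may assume that it turns on the right.

Then $t_+(e_2)=\tau<T(e_2)/2$, which implies $p+q>0$. In particular $e_1>0$. The first particle cannot turn on the left, because $t_-(e_1)>\pi$. So it turns on the right or not at all, and in both cases $\tau\le t_+(e_1)$.

If $e_1<e_2$, then $p+q>0$ and \eqref{soft} give $t_+(e_1)<t_+(e_2)=\tau$, a contradiction. If $e_1=e_2$, then $s_1=-s_2$ at both zeros. So the first particle turns on the left, which we have excluded.
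\end{proof}

We count crossings with the measure
\[
 m\,dw\,,\qquad m=(1-B)\,Q\,,
\]
which is invariant under $\Phi^t$. By \eqref{orders} and Lemma \ref{metric}, we can take $E$ so small that
\begin{equation}\label{small}
 0<m\le1-\tfrac13|w|^2\quad\text{and}\quad g\ge\big(1-\tfrac1{72}|w|^2\big)(dx^2+dy^2)\,.
\end{equation}
We extend $m$ by zero outside $\overline\Omega$ and define
\[
 F(x,a)=\frac12\int_\R|a-r|\,m(x,r)\,dr\,,\qquad
 \mathcal N(Y)=\int_0^\pi\!\!\int_DF(x,a)\,dz\,dt\,.
\]
In the second formula $a$ is the first component of the velocity of $Y$. We define $\mathcal N(X)$ in the same way.

\begin{lemma}\label{crofton}
Every regular path with endpoint $h$ satisfies $\mathcal N(Y)\ge\mathcal N(X)$.
\end{lemma}
\begin{proof}
Let $\gamma$ be an absolutely continuous function on $[0,\pi]$. Let $n(\gamma,w)$ be the number of times $t\in(0,\pi)$ with $\gamma(t)=\xi(t,w)$. Consider the map
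\[
 (t,r)\mapsto\Phi^{-t}\big(\gamma(t),r\big)\,,
\]
defined for those $t\in(0,\pi)$ and $r$ for which $(\gamma(t),r)\in\Omega$. A label $w$ has exactly $n(\gamma,w)$ preimages. The flow preserves $m\,dw$ and the first component of $Z$ is $s$, so the pullback of $m\,dx\wedge ds$ is $m(\gamma,r)(\gamma'-r)\,dt\wedge dr$. The map becomes Lipschitz when the graph of $\gamma$ is parametrized by arclength. Hence the area formula gives
\begin{equation}\label{count}
 \int_0^\pi F(\gamma,\gamma')\,dt=\frac12\int_\Omega n(\gamma,w)\,m(w)\,dw\,.
\end{equation}

Now fix $z\in D$, and let $\gamma$ and $\gamma_0$ be the first components of $Y^t(z)$ and $X^t(z)$. They agree at $t=0$ and at $t=\pi$. Let us discard the null set of labels $w$ for which $\gamma_0-\xi(\cdot,w)$ vanishes at one of these two times. For the other labels $n(\gamma_0,w)\le1$ by Lemma \ref{once}. If equality holds, then $\gamma_0-\xi(\cdot,w)$ has opposite signs at $0$ and $\pi$, and so $n(\gamma,w)\ge1$.

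Thus $n(\gamma,w)\ge n(\gamma_0,w)$ for almost all $w$. We insert this in \eqref{count}, integrate over $z$, and use that $Y^t$ and $X^t$ preserve area.
\end{proof}

\subsection{The lower bound}

The last ingredient is an inequality at a fixed time.

\begin{lemma}\label{calibration}
Every bounded divergence free field $V=(a,b)$ tangent to $\partial D$ satisfies
\[
 \tfrac12\|V\|^2-\tfrac12\|U\|^2\ge\int_D\Big(F(x,a)-F(x,s)+y\,(a-s)+\frac{|w|^2}{144}\,|V-U|^2\Big)\,dz\,.
\]
\end{lemma}
\begin{proof}
Since $m$ is even in $s$, we have $\partial_aF(x,a)=\int_0^am(x,r)\,dr$ and $\partial_a^2F=m$. Put $K=\partial_aF(x,s)$, which is a smooth function on $\overline\Omega$. By \eqref{profile},
\[
 d(\beta-y\,dx-K\,dx)=(Q-BQ-m)\,ds\wedge dx=0\,.
\]
Hence $\beta=(K+y)\,dx+dW$ for some smooth function $W$ of the labels. On $\overline D$ the function $W$ and the coefficients of $dW$ are continuous, so $W\in C^1(\overline D)$. Therefore $\int_DdW(V-U)=0$, and
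\begin{equation}\label{expand}
 \tfrac12\|V\|^2-\tfrac12\|U\|^2=\tfrac12\|V-U\|^2+\int_D(K+y)(a-s)\,dz\,.
\end{equation}

By Taylor's formula $K\,(a-s)=F(x,a)-F(x,s)-R$, where
\[
 R=(a-s)^2\int_0^1(1-\theta)\,m(x,r_\theta)\,d\theta\,,\qquad r_\theta=s+\theta(a-s)\,.
\]
We always have $m\le1$. If $|r_\theta|\ge|s|/2$, then $m(x,r_\theta)\le1-|w|^2/12$ by \eqref{small}. The set of $\theta\ge0$ with $|r_\theta|<|s|/2$ is empty or an interval of the form $(\theta_0,3\theta_0)$. The weight $1-\theta$ is decreasing, so the other values of $\theta$ carry at least one third of the total weight. Consequently
\[
 R\le\tfrac12\big(1-\tfrac1{36}|w|^2\big)(a-s)^2\,.
\]
Inserting this and the bound for $g$ from \eqref{small} in \eqref{expand} proves the Lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Lemma \ref{upper} only (b) remains. Let $Y$ be a regular path with endpoint $h$ and finite action, and put $\rho=|w|^2/144$. Integrating Lemma \ref{calibration} in time gives
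\begin{equation}\label{plus}
 \A(Y)-\A_0\ge\mathcal N(Y)-\mathcal N(X)+C(Y)-C(X)+\int_0^\pi\!\!\int_D\rho\,|V-U|^2\,.
\end{equation}
We can also apply the Lemma to the reflected field $\big(a(t,x,-y),-b(t,x,-y)\big)$. The reflection preserves $g$ and $\rho$, leaves $\A$ and $\mathcal N$ unchanged, and changes the signs of $C$ and $U$. Hence
\begin{equation}\label{minus}
 \A(Y)-\A_0\ge\mathcal N(Y)-\mathcal N(X)-C(Y)-C(X)+\int_0^\pi\!\!\int_D\rho\,|V+U|^2\,.
\end{equation}
We use \eqref{plus} if $C(Y)\ge0$ and \eqref{minus} otherwise. Lemmas \ref{class} and \ref{crofton} then give (b).
\end{proof}

\section{Vorticity}

Let us look at what becomes of minimizing sequences. Since $|y|$ is comparable to $x^2|s|+|s|^3$, the vorticity of $U$ satisfies
\[
 |\zeta|=\frac1B\asymp\frac1{x^2+|y|^{2/3}}\,.
\]
Moreover $\int_D|\zeta|^q\,dz=\int_\Omega B^{1-q}Q\,dw$, so $\zeta\in L^q(D)$ exactly when $q<2$.

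\begin{theorem}\label{vorticity}
Let $Y_n$ be regular paths with endpoint $h$, velocities $V_n$ and vorticities $\zeta_n$. If $\A(Y_n)\to\A_0$, then there are signs such that $\pm V_n\to U$ in $L^2((0,\pi)\times D)$, and
\[
 \int_0^\pi\|\zeta_n\|_{L^2(D)}\,dt\to\infty\,.
\]
\end{theorem}
\begin{proof}
By statement (b) of Theorem \ref{main} we can choose the signs so that $\pm V_n\to U$ in measure. The $L^2$ norms converge because the actions do, so the convergence is strong. The time averages of $\pm\zeta_n$ then converge to $\zeta$ as distributions. If the last claim were false, a subsequence of these averages would be bounded in $L^2(D)$, which is impossible because $\zeta\notin L^2(D)$.
\end{proof}

The singularity is also visible in the maps $X^t$. A particle starting at $(0,y)$ has the horizontal position $(6y)^{1/3}\sin t$ to leading order. So $X^t$ fails to be Lipschitz for every $0<t<\pi$, although $X^0$ and $X^\pi$ are of class $C^k$.

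The same variational problem appears in reduced magnetohydrodynamics. There $t$ is the coordinate along a strong guide field, $\A$ is the energy of the transverse field, $h$ is the map between the footpoints of the field lines, and the vorticity is the current density. Parker \cite{parker} argued that relaxation with fixed footpoints produces singular currents. Whether this can happen for a regular footpoint map has been disputed \cite{vB,ZHQB}. In our Euclidean examples the footpoint map has any prescribed finite smoothness, and the state of least energy has infinite current density. The singular set is a single field line rather than a sheet, and we do not claim that the phenomenon is generic.

\end{document}
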